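\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[The Weyl law for Neumann and Robin Laplacians]
{A necessary and sufficient condition for the Weyl law for Neumann and Robin Laplacians on arbitrary domains}
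\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We characterise the open sets of finite volume in $\R^d$, and the non-negative Robin coefficients, for which the Laplacian obeys the Weyl law. The Neumann case is included and no regularity is assumed. The law holds if and only if the number of disjoint capacitors with energy below $\lambda$ and volume at most $\lambda^{-d/2}$ is $o(\lambda^{d/2})$. For simply connected planar domains we turn this into a condition on Whitney squares. We also show that for a constant positive Robin coefficient the Weyl law holds on every planar open set with finite area and boundary of finite length.
\end{abstract}

\maketitle

\section{Introduction}

Consider the Laplacian on an open set $\Omega\subset\R^d$, $d\ge2$, of finite volume, and let $N(\lambda)$ count its eigenvalues below $\lambda$. The Weyl law \cite{we} is the relation
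\begin{equation}\label{weyl}
N(\lambda)=L_d\,|\Omega|\,\lambda^{d/2}+o(\lambda^{d/2}),\qquad\lambda\to\infty,
\end{equation}
where $(2\pi)^dL_d$ is the volume of the unit ball. Under Dirichlet conditions it holds for every such $\Omega$, see \cite{ro}. Under Neumann conditions it can fail, and essential spectrum can appear \cite{hss}. Discreteness of the Neumann spectrum was characterised by Maz'ya in terms of capacities \cite{ma}. For \eqref{weyl}, as far as we know, only sufficient conditions and results on special classes of domains are available. In particular, Netrusov and Safarov \cite{ns} proved \eqref{weyl} for bounded domains with H\"older boundary of order $\alpha>1-1/d$ and showed that this range is sharp; see also \cite{di}.

The best understood irregular domains are the cusps
\begin{equation}\label{cusp}
\{(x,y)\in\R^2:\ x>1,\ |y|<f(x)\}.
\end{equation}
Under suitable assumptions on $f$, the Neumann counting function is asymptotic to the sum of the Weyl term and the counting function of a one-dimensional operator \cite{ber,jms}. Kova\v r\'\i k \cite{ko} obtained such a formula for the Robin condition $\pd_nu+hu=0$, $h\ge0$, and found that for constant $h>0$ the threshold for \eqref{weyl} is $f(x)\sim x^{-2}$. On general bounded domains with constant $h>0$, the theory of Daners \cite{da} gives discreteness and the bound $N(\lambda)=O(\lambda^d)$.

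Our aim is to decide, for arbitrary $\Omega$ and $h\ge0$, whether \eqref{weyl} holds and how fast $N(\lambda)$ grows. On a cusp the Weyl law is destroyed by a large number of small disjoint regions, each of which supports a function of low energy. We call such regions traps, and we prove that they are the only possible obstruction (Theorem \ref{t-weyl}). Counting traps also determines every polynomial order of growth of $N(\lambda)$ (Theorem \ref{t-order}). For simply connected planar domains we obtain a criterion without capacities, which in the Neumann case involves only the areas and the adjacency of Whitney squares (Theorem \ref{t-plane}). Finally, for constant $h>0$ in the plane, a boundary of finite length is always enough for \eqref{weyl} (Theorem \ref{t-length}). This is false for $h=0$.

Disjoint capacitors are a standard tool for bounding $N(\lambda)$ from below \cite{gny}. Bounds from above are higher order Cheeger inequalities. These were proved for graphs by Lee, Oveis Gharan and Trevisan \cite{lot} and by Louis, Raghavendra, Tetali and Vempala \cite{lrtv}; see \cite{mi} for Markov operators and \cite{hmw,hs} for capacitary versions. For the $k$-th eigenvalue they lose a factor which grows with $k$. A logarithmic loss is unavoidable for general graphs, although it is absent for planar ones \cite{lot}, and any unbounded loss is too large for \eqref{weyl}. The key point of this paper is that the loss disappears if traps of all energies $s\lambda$, $s\geq 1$, are counted with the weight $s^{-p}$, where $p$ may be arbitrarily large. To show this we combine the spectral embedding and radial localisation of \cite{lot} with a selection of doubling balls, a device from non-doubling harmonic analysis \cite{to}.

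The results are stated in section \ref{main}, and the inequality just described is proved in section \ref{aux}. Section \ref{proofs} contains the proofs of the theorems. There, as in \cite{ko}, a ground state representation removes the boundary term. We then pass to a tree, an idea used by Evans and Harris \cite{eh} for generalised ridged domains; for eigenvalue estimates on trees see also \cite{nas}. Two extensions are given in section \ref{gen}.

\section{Preliminaries and notation}\label{prelim}

All functions are real valued, and $\Ha^{d-1}$ denotes Hausdorff measure. Let $\Omega\subset\R^d$ be open and non-empty, and let $\sigma$ be a non-negative Borel measure on $\pd\Omega$, not necessarily finite. We put
$$
Q_\sigma[u]=\int_\Omega|\nabla u|^2\,dx+\int_{\pd\Omega}u^2\,d\sigma .
$$
The Robin condition with coefficient $h$ corresponds to $d\sigma=h\,d\Ha^{d-1}$. For $\sigma\neq0$ the form is considered on
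$$
\D=\{u\in H^1(\Omega)\cap C(\overline\Omega):\ Q_\sigma[u]<\infty\}.
$$
For $\sigma=0$ we let $\D$ consist of all Borel functions in $H^1(\Omega)$, extended by zero to $\pd\Omega$.

Let $\V$ be the closure of $\D$ in $H^1(\Omega)\oplus L^2(\pd\Omega,\sigma)$. The operator $A_\sigma$ in $L^2(\Omega)$ is generated by $Q_\sigma$ on the orthogonal complement of the kernel of the natural map $\V\to L^2(\Omega)$. This is the usual Robin Laplacian on a rough set \cite{aw,da}, and $A_0$ is the Neumann Laplacian. Projecting onto the complement leaves the function in $\Omega$ unchanged and does not increase $Q_\sigma$. Hence the dimension of the spectral subspace of $A_\sigma$ for $[0,\lambda)$, which may be infinite, equals
\begin{equation}\label{glazman}
N(\lambda)=\sup\big\{\dim L:\ L\subset\D,\ Q_\sigma[u]<\lambda\|u\|^2\ \text{ for } 0\neq u\in L\big\}.
\end{equation}
Here $L$ runs over finite-dimensional subspaces and $\|\cdot\|$ is the $L^2$ norm. A supremum of this kind does not change if the space of test functions is replaced by its closure in $\V$.

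For Borel sets $F\subset\Omega$ and $F\subset U\subset\overline\Omega$ let
$$
\capa(F,U)=\inf\Big\{\int_\Omega|\nabla u|^2dx:\ u\in\D,\ \one_F\le u\le\one_U\Big\}.
$$

\begin{definition}
The pair $(F,U)$ is a \emph{$\lambda$-trap} if
\begin{equation}\label{trap}
\capa(F,U)+\sigma(U\cap\pd\Omega)<\lambda\,|F|.
\end{equation}
Traps are called disjoint if their sets $U$ are pairwise disjoint. We denote by $P(\lambda)$ the supremum of the number of disjoint $\lambda$-traps. For $0<\kappa\le1$, we define $P_\kappa(\lambda)$ in the same way using only traps with $|U\cap\Omega|\le\kappa\lambda^{-d/2}$.
\end{definition}

For the second counting function we assume that $\Omega$ is connected and $|\Omega|<\infty$. Fix a Whitney decomposition of $\Omega$ into closed dyadic cubes $I$ with centres $x_I$ and sides $\ell(I)$, so that $\operatorname{diam}I\le\operatorname{dist}(I,\pd\Omega)\le4\operatorname{diam}I$. Cubes that touch are called neighbours. Neighbours have comparable sides, and the concentric cubes $I^*=\frac98I\subset\Omega$ have bounded overlap \cite[Chap.~VI]{st}. When speaking of disjoint unions of cubes we ignore their faces.

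Fix a cube $I_0$. For each $I\ne I_0$ choose a \emph{parent} $I^-$, that is, a neighbour which is one step closer to $I_0$ in the graph of neighbours. This defines a tree with root $I_0$. The \emph{shadow} $S_I$ is the union of $I$ and all its descendants.

Let $w$ minimise $Q_\sigma$ among the elements of $\V$ equal to $1$ on $I_0$. By Lemma \ref{l-w}, $w$ is positive in $\Omega$ and harmonic outside $I_0$. Note that $w\equiv1$ if $\sigma=0$. We set
$$
d\mu=w^2dx,\qquad r_I=\ell(I)^{2-d}\,w(x_I)^{-2}.
$$

\begin{definition}
A \emph{channel} of level $j\in\Z$ is a connected component $\gamma$, in the tree, of the set $\{I:2^{-j-1}<\mu(S_I)\le2^{-j}\}$. We put
$$
a_\gamma=\sum_{I\in\gamma}r_I\,\mu(S_I),\qquad M(\lambda)=\#\{\gamma:\ a_\gamma>1/\lambda\}.
$$
\end{definition}

A channel cannot contain a cube together with two of its children, and $\mu(S_I)\to0$ along every infinite branch. Thus each channel is a finite descending path. We write $S_\gamma$ and $T_\gamma$ for the shadows of its first and last cube, $m_\gamma=2^{-j}$ and $R_\gamma=\sum_{I\in\gamma}r_I$. Then
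\begin{equation}\label{chan}
\tfrac12m_\gamma<\mu(T_\gamma)\le\mu(S_\gamma)\le m_\gamma,\qquad a_\gamma\le m_\gamma R_\gamma\le2a_\gamma .
\end{equation}
Since $\mu(S_I)$ decreases along branches, distinct channels of the same level have disjoint sets $S_\gamma$.

\section{Main results}\label{main}

\begin{theorem}\label{t-order}
For every $p>0$ there is a constant $C_p$, depending only on $p$, such that for every open set $\Omega$, every $\sigma$ and every $\lambda>0$
\begin{equation}\label{order}
P(\lambda)\le N(\lambda)\le C_p\,\sup_{s\ge1}\,s^{-p}P(s\lambda).
\end{equation}
\end{theorem}

\begin{remark}
The volume may be infinite here. By \eqref{order}, $N(\lambda)=O(\lambda^p)$ if and only if $P(\lambda)=O(\lambda^p)$, and likewise with $o$ in place of $O$. If $P(2\lambda)\le CP(\lambda)<\infty$ for large $\lambda$, then $N(\lambda)$ and $P(\lambda)$ are comparable for large $\lambda$.
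\end{remark}

\begin{theorem}\label{t-weyl}
Let $\Omega\subset\R^d$ be any open set of finite volume, let $\sigma$ be arbitrary, and let $0<\kappa\le1$. Then $A_\sigma$ satisfies the Weyl law \eqref{weyl} if and only if
$$
P_\kappa(\lambda)=o(\lambda^{d/2}),\qquad\lambda\to\infty.
$$
More precisely, $\liminf\lambda^{-d/2}N(\lambda)\ge L_d|\Omega|$, and with $C$ depending only on $d$,
\begin{equation}\label{excess}
\limsup_{\lambda\to\infty}\frac{P_\kappa(\lambda)}{\lambda^{d/2}}\le
\limsup_{\lambda\to\infty}\frac{N(\lambda)}{\lambda^{d/2}}-L_d|\Omega|\le
C\limsup_{\lambda\to\infty}\frac{P_\kappa(\lambda)}{\lambda^{d/2}} .
\end{equation}
\end{theorem}

For simply connected planar domains, the supremum over families of traps can be replaced by the single sequence $(a_\gamma)$.

\begin{theorem}\label{t-plane}
Let $\Omega\subset\R^2$ be a simply connected domain of finite area. If $\sigma\ne0$, assume also that its boundary on the Riemann sphere is a Jordan curve. Then
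\begin{enumerate}
\item[(a)] $A_\sigma$ satisfies \eqref{weyl} if and only if $M(\lambda)=o(\lambda)$;
\item[(b)] for $p\ge1$, we have $N(\lambda)=O(\lambda^p)$ if and only if $M(\lambda)=O(\lambda^p)$.
\end{enumerate}
The conditions on $M$ are sufficient on every connected open set of finite area and for every $\sigma$.
\end{theorem}

\begin{remark}
For the Neumann Laplacian $a_\gamma=\sum_{I\in\gamma}|S_I|$, so the criterion is purely geometric and covers all simply connected domains of finite area. A Robin coefficient enters only through the function $w$. Unlike \cite{jms,ko}, we do not obtain an exact asymptotic coefficient when \eqref{weyl} fails.
\end{remark}

Let $k_\Omega$ be the quasihyperbolic distance, defined by the length element $|dx|/\operatorname{dist}(x,\pd\Omega)$. The hypothesis below is familiar from the theory of Poincar\'e inequalities \cite{ss}.

\begin{corollary}\label{c-qh}
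Let $\Omega\subset\R^2$ be a connected open set of finite area with $\int_\Omega k_\Omega(x_0,x)\,dx<\infty$ for some $x_0\in\Omega$. Then \eqref{weyl} holds for every $\sigma$, including $\sigma=0$.
\end{corollary}

\begin{theorem}\label{t-length}
Let $|\Omega|<\infty$ and $d\sigma=h\,d\Ha^{d-1}$, where $h:\pd\Omega\to(0,\infty)$ is a Borel function with $\int_{\pd\Omega}h^{1-d}\,d\Ha^{d-1}<\infty$. If $d=2$, then the Weyl law \eqref{weyl} holds. If $d\ge3$, then $N(\lambda)=o(\lambda^{d-1})$.
\end{theorem}

\subsection{Examples}

\subsubsection{Power cusps}
Take \eqref{cusp} with $f(x)=x^{-\alpha}$, $\alpha>1$, and constant $h>0$. Let $U$ be the slab $t<x<t+12\lambda^{-1/2}$ and $F$ its middle third. For large $\lambda$ this is a trap counted by $P_1(\lambda)$ whenever $4h/\lambda\le f(t)\le\lambda^{-1/2}/24$. Hence $P_1(\lambda)\ge c\lambda^{1/2+1/\alpha}$, which is the order of the one-dimensional term in \cite{ko}.

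\subsubsection{Rooms and passages}
To one side of a large square attach disjoint square rooms of side $2^{-j}$, $j\ge1$, by passages of length $2^{-j}$ and width $j8^{-j}$. For $\sigma=0$ and $\lambda>j$, the $j$-th room and its passage form a $\lambda$-trap. Thus $P_1(\lambda)\ge\lambda-O(\log\lambda)$, and the Neumann Laplacian violates \eqref{weyl}. The boundary has finite length, so \eqref{weyl} holds for every constant $h>0$.

\subsubsection{Unions of balls}
Let $\Omega$ be a union of well separated balls of radii $\rho_j$, and let $h>0$ be constant. The $j$-th ball is a $\lambda$-trap when $dh/\rho_j<\lambda$. The radii $\rho_j=(j\log^2j)^{-1/(d-1)}$ show that the exponent $d-1$ in Theorem \ref{t-length} cannot be lowered. For $d=2$ and $\rho_j=1/j$ the length diverges only logarithmically, and \eqref{weyl} fails.

\section{Auxiliary material}\label{aux}

Let $(X,m)$ be a measure space, $\F$ a linear space of square integrable functions on $X$, and $\E$ a non-negative quadratic form on $\F$. For $u=(u_1,\dots,u_k)\in\F^k$ we write $\E[u]=\sum_i\E[u_i]$.

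\begin{assumption}\label{markov}
If $u\in\F^k$ and $\Phi:\R^k\to\R^n$ is Lipschitz with $\Phi(0)=0$, then $\Phi(u)\in\F^n$ and $\E[\Phi(u)]\le\operatorname{Lip}(\Phi)^2\,\E[u]$.
\end{assumption}

This holds for $Q_\sigma$ on $\D$, since $|\Phi(u)|\le\operatorname{Lip}(\Phi)|u|$ and $|\pd_j\Phi(u)|\le\operatorname{Lip}(\Phi)|\pd_ju|$ a.e. It also holds for weighted Dirichlet integrals, and it is preserved on restricting to the functions that vanish on a given set.

Define $N(\lambda;\E)$ as in \eqref{glazman}. Let $\Pi(\lambda;\E)$ be the supremum of the number of functions $v_i\in\F$ with $\E[v_i]<\lambda\|v_i\|^2$ and with pairwise disjoint sets $\{v_i\ne0\}$.

\begin{proposition}\label{key}
Under Assumption \ref{markov}, for all $p>0$ and $\lambda>0$,
$$
N(\lambda;\E)\le C_p\,\sup_{s\ge1}\,s^{-p}\,\Pi(s\lambda;\E),
$$
where $C_p$ depends only on $p$.
\end{proposition}

\begin{proof}
Denote the supremum by $A$ and assume that it is finite. Let $u_1,\dots,u_k\in\F$ be orthonormal with $\E[u_i]<\lambda$. We have to show that $k\le C_pA$.

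Put $u=(u_1,\dots,u_k)$. Let $\nu$ be the image of the measure $|u|^2dm$ under the map $u/|u|$ into the unit sphere of $\R^k$. Its total mass is $k$. Write $B(\xi,\rho)$ for the closed balls of the sphere in the Euclidean distance. For every unit vector $\xi$ we have $\int\langle\xi,\eta\rangle^2d\nu(\eta)=1$. Since $\langle\xi,\eta\rangle\ge\frac12$ on $B(\xi,1)$, this gives
\begin{equation}\label{spread}
\nu(B(\xi,1))\le4 .
\end{equation}

Let $0<\rho,\delta\le1$, and let $G$ be a Borel subset of the sphere such that
\begin{equation}\label{doubling}
\nu(B(\xi,\rho))\le4\rho^{2p+1},\quad
\nu(B(\xi,\rho/4))\ge\delta\,\nu(B(\xi,\rho))\qquad\forall\,\xi\in G .
\end{equation}
We claim that $g=\nu(G)/k$ satisfies
\begin{equation}\label{claim}
(\delta g)^{p+1}\le32\cdot400^p\,\frac Ak\,\rho .
\end{equation}
We may assume $g>0$. Choose a maximal set $\xi_1,\dots,\xi_n\in G$ with mutual distances greater than $\rho$. The balls $B(\xi_i,\rho)$ cover $G$. Put
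$$
\Phi_i(y)=\Big(2|y|-\frac4\rho\,\big|y-|y|\xi_i\big|\Big)_+,\qquad v_i=\Phi_i(u).
$$
Each $\Phi_i$ is positively homogeneous of degree one and has Lipschitz constant at most $10/\rho$. On the sphere it is at most $2$, it is at least $1$ on $B(\xi_i,\rho/4)$, and it vanishes where $|y-\xi_i|\ge\rho/2$. So at most one $\Phi_i$ is non-zero at any point, and $\Phi=(\Phi_i)$ satisfies $\operatorname{Lip}(\Phi)^2\le200/\rho^2$. Consequently
$$
\sum_i\E[v_i]\le\frac{200\,k\lambda}{\rho^2},\qquad
\sum_i\|v_i\|^2\ge\delta gk,\qquad
\|v_i\|^2\le16\rho^{2p+1}.
$$
Let $s=400/(\rho^2\delta g)\ge1$. The indices with $\E[v_i]\ge s\lambda\|v_i\|^2$ contribute at most $\delta gk/2$ to the second sum. Counting the other indices, we get
$$
\frac{\delta gk}{32\rho^{2p+1}}\le\Pi(s\lambda;\E)\le As^p,
$$
which is \eqref{claim}.

Now let $\rho_j=4^{-j}$ and consider the inequality
\begin{equation}\label{thin}
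\nu(B(\xi,\rho_j))\le4\rho_j^{2p+1}.
\end{equation}
By \eqref{spread} it holds for $j=0$. Let $G_j$ be the set of $\xi$ for which it holds at $j$ and fails at $j+1$, and let $G_\infty$ be the set where it holds for all $j\ge0$. These Borel sets cover the sphere. The set $G_j$ satisfies \eqref{doubling} with $\rho=\rho_j$ and $\delta=4^{-2p-1}$. Summing the resulting bounds \eqref{claim} we obtain
\begin{equation}\label{sum}
\frac1k\sum_{j\ge0}\nu(G_j)\le C_p'\,\Big(\frac Ak\Big)^{1/(p+1)}.
\end{equation}

It remains to prove that $\nu(G_\infty)=0$, for then the left side of \eqref{sum} is at least $1$. Here constants may depend on $k$ and $A$. Let
$$
H_j=\{\xi\in G_\infty:\ \nu(B(\xi,\rho_{j+1}))\ge4^{-k-1}\nu(B(\xi,\rho_j))\}.
$$
By \eqref{claim} with $\delta=4^{-k-1}$, we have $\sum_j\nu(H_j)<\infty$. Thus $\nu$-almost every $\xi\in G_\infty$ lies in only finitely many $H_j$. Such a point belongs, for all large $j$, to the set $Z_j=\{\xi:\nu(B(\xi,\rho_j))\le\rho_j^k\}$. But $Z_j$ is covered by $O(\rho_j^{1-k})$ balls of radius $\rho_j$ centred in $Z_j$. Hence $\nu(Z_j)=O(\rho_j)$, and $\nu(G_\infty)=0$.
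\end{proof}

To pass from functions to traps we use Maz'ya's truncation argument \cite{ma}.

\begin{lemma}\label{trunc}
Let $u\in\D$ and $Q_\sigma[u]<\lambda\|u\|^2$. For some $t>0$, the function $v=\min\{1,(|u|/t-1)_+\}$ and the sets $F=\Omega\cap\{|u|\ge2t\}$, $U=\{|u|>t\}$ satisfy
$$
\int_\Omega|\nabla v|^2dx+\sigma(U\cap\pd\Omega)<16\lambda|F|.
$$
In particular, $(F,U)$ is a $16\lambda$-trap. The same inequality holds for the form $\int|\nabla u|^2d\mu$ in $L^2(\Omega,\mu)$, with $\mu$ in place of Lebesgue measure and without the boundary term.
\end{lemma}

\begin{proof}
Let $v_j,F_j,U_j$ correspond to $t=2^j$, $j\in\Z$. Summing geometric series under the integrals gives
$$
\sum_j4^j\Big(\int_\Omega|\nabla v_j|^2dx+\sigma(U_j\cap\pd\Omega)\Big)\le\frac43\,Q_\sigma[u],
\qquad\sum_j4^j|F_j|\ge\frac{\|u\|^2}{12}.
$$
So the inequality holds for some $j$. The weighted case is identical.
\end{proof}

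We shall also need the following consequence of the maximal theorem \cite{bo}. For balls $B_i\subset\R^d$, numbers $b_i\ge0$ and $\Lambda\ge1$,
\begin{equation}\label{boj}
\Big\|\sum_ib_i\one_{\Lambda B_i}\Big\|_{L^2(\R^d)}\le C(d,\Lambda)\,\Big\|\sum_ib_i\one_{B_i}\Big\|_{L^2(\R^d)} .
\end{equation}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{t-order}]
By \eqref{trap}, every $\lambda$-trap carries a function $u\in\D$ with
\begin{equation}\label{test}
\one_F\le u\le\one_U,\qquad\int_\Omega|\nabla u|^2dx+\sigma(U\cap\pd\Omega)<\lambda|F|.
\end{equation}
Then $Q_\sigma[u]<\lambda\|u\|^2$. Functions carried by disjoint traps are orthogonal both in $L^2$ and for $Q_\sigma$, so $P(\lambda)\le N(\lambda)$. By Lemma \ref{trunc}, $\Pi(\lambda;Q_\sigma)\le P(16\lambda)$. The upper bound now follows from Proposition \ref{key}.
\end{proof}

\subsection{Step 1}
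From now on $|\Omega|<\infty$. We first split off the interior of $\Omega$. For a compact set $K\subset\Omega$ with interior $K^\circ$, let $\D_K=\{u\in\D:u=0\text{ on }K\}$, and define $N_K(\lambda)$ by \eqref{glazman} with $\D_K$ in place of $\D$.

Choose smooth functions with $\chi_0^2+\chi_1^2=1$, $\chi_0\in C_0^\infty(\Omega)$, $\chi_1\geq0$ and $\chi_1=0$ on $K$. With $c=\sup(|\nabla\chi_0|^2+|\nabla\chi_1|^2)$ we have
\begin{equation}\label{ims}
Q_\sigma[\chi_0u]+Q_\sigma[\chi_1u]\le Q_\sigma[u]+c\|u\|^2,\qquad u\in\D.
\end{equation}
Moreover, $C_0^\infty(K^\circ)$ and $\D_K$ are orthogonal in $L^2$ and for $Q_\sigma$. Writing $N^D_G$ for the Dirichlet counting function of an open set $G$, we conclude that
\begin{equation}\label{bracket}
N^D_{K^\circ}(\lambda)+N_K(\lambda)\le N(\lambda)\le N^D_\Omega(\lambda+c)+N_K(\lambda+c).
\end{equation}
Let $e$ be the middle expression in \eqref{excess}, and let $e_K=\limsup\lambda^{-d/2}N_K(\lambda)$. The Weyl law for the Dirichlet Laplacian \cite{ro} gives $\liminf\lambda^{-d/2}N(\lambda)\ge L_d|\Omega|$ and
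\begin{equation}\label{eK}
e\le e_K\le e+L_d\,|\Omega\setminus K^\circ|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t-weyl}]
Let $\lambda\ge c$, and let $u$ be as in \eqref{test} for a trap with $|U\cap\Omega|\le\lambda^{-d/2}$. The Faber--Krahn inequality implies $\|\nabla v\|^2\ge2\,|\{v\ne0\}|^{-2/d}\|v\|^2$ for $v\in H^1(\R^d)$. Hence $Q_\sigma[\chi_0u]\ge(\lambda+c)\|\chi_0u\|^2$, and \eqref{ims} yields $Q_\sigma[\chi_1u]<(\lambda+c)\|\chi_1u\|^2$. Therefore $P_\kappa(\lambda)\le N_K(\lambda+c)$. Using \eqref{eK} and letting $K$ exhaust $\Omega$, we get the first inequality in \eqref{excess}.

Conversely, the traps which Lemma \ref{trunc} produces from functions in $\D_K$ do not meet $K$. Among disjoint $t$-traps of this kind, at most $\kappa^{-1}|\Omega\setminus K|\,t^{d/2}$ have $|U\cap\Omega|>\kappa t^{-d/2}$. Proposition \ref{key} on $\D_K$, with $p=d/2$, thus gives
$$
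\lambda^{-d/2}N_K(\lambda)\le C\sup_{t\ge16\lambda}t^{-d/2}P_\kappa(t)+C\kappa^{-1}|\Omega\setminus K|.
$$
Let $\lambda\to\infty$, use \eqref{eK}, and let $K$ exhaust $\Omega$.
\end{proof}

\subsection{Step 2}
We next show that a small trap must use a definite amount of boundary lying outside any fixed finite collection of separated Lipschitz pieces. Put $d'=d/(d-1)$. By a \emph{graph} we mean here a rotated graph of a $1$-Lipschitz function on $\R^{d-1}$. We need two facts about $BV$ functions.

First, for every graph $G$ and every $v\in BV(\R^d)$,
\begin{equation}\label{half}
\|v\|_{d'}\le C_0\,|Dv|(\R^d\setminus G),\qquad C_0=C_0(d).
\end{equation}
This follows by flattening $G$, reflecting each half-space and applying the Sobolev inequality.

Second, let $Z$ be closed with $\Ha^{d-1}(Z)<\infty$, and let $v\in W^{1,1}(\R^d\setminus Z)$ with $0\le v\le1$. Then $v\in BV(\R^d)$ and
\begin{equation}\label{sbv}
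|Dv|\le|\nabla v|\,dx+\Ha^{d-1}|_{Z'},
\end{equation}
where $Z'\subset Z$ is a Borel set contained in a countable union of graphs; see \cite[Prop.~4.4 and Thm.~3.78]{afp}.

\begin{proof}[Proof of Theorem \ref{t-length}]
The measure $d\tau=h^{1-d}d\Ha^{d-1}$ on $\pd\Omega$ is finite. By H\"older's inequality,
\begin{equation}\label{holder}
\Ha^{d-1}(Y)\le\sigma(Y)^{1/d'}\tau(Y)^{1/d}\qquad\text{for Borel sets }Y\subset\pd\Omega.
\end{equation}
Let $\Gamma$ be a countable union of graphs of maximal $\tau$-measure. Then every graph meets $\pd\Omega\setminus\Gamma$ in an $\Ha^{d-1}$-null set. Given $\eps>0$, choose disjoint compact sets $E_1,\dots,E_n$, each contained in a graph $G_i$, whose union $E$ satisfies $\tau(\Gamma\setminus E)<\eps$. Take a smooth partition of unity $\zeta_1,\dots,\zeta_n$ on $\R^d$, with bounded gradients, such that $\zeta_i=0$ on $E_j$ for $j\ne i$. Applying \eqref{half} to $\zeta_iv$ and $G_i$ and summing, we find
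\begin{equation}\label{sob}
\|v\|_{d'}\le C_0\,|Dv|(\R^d\setminus E)+C_\eps\|v\|_1 .
\end{equation}

Fix $\kappa\leq 1$ with $16C_0\kappa^{1/d}\le1$. Let $(F,U)$ be a $\lambda$-trap with $|U\cap\Omega|\le\kappa\lambda^{-d/2}$, and let $u$ be as in \eqref{test}. Put $v=(2u-1)_+^2$ in $\Omega$ and $v=0$ elsewhere. The set $Z=\pd\Omega\cap\{u\ge\frac12\}$ is closed and contained in $U$, and $\Ha^{d-1}(Z)<\infty$ by \eqref{holder}. Since $u$ is continuous, $v$ vanishes near each point of $\pd\Omega\setminus Z$. So \eqref{sbv} applies. As $|F|\le\|v\|_1$, we also have
$$
\|\nabla v\|_1\le4\|v\|_1^{1/2}\|\nabla u\|\le4\sqrt\lambda\,\|v\|_1,\qquad
\|v\|_1\le\kappa^{1/d}\lambda^{-1/2}\|v\|_{d'}.
$$
For $\sqrt\lambda\ge4C_\eps$ the volume terms in \eqref{sob} can therefore be absorbed in the left side. With \eqref{holder} and \eqref{trap} this leaves
$$
|F|^{1/d'}\le\|v\|_{d'}\le2C_0\,\Ha^{d-1}(Z\cap\Gamma\setminus E)
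\le2C_0\,(\lambda|F|)^{1/d'}\,\tau(U\cap\Gamma\setminus E)^{1/d}.
$$
Hence $\tau(U\cap\Gamma\setminus E)\ge(2C_0)^{-d}\lambda^{1-d}$. Summing over disjoint traps gives $P_\kappa(\lambda)\le(2C_0)^d\eps\lambda^{d-1}$ for large $\lambda$. Thus $P_\kappa(\lambda)=o(\lambda^{d-1})$.

For $d=2$ we apply Theorem \ref{t-weyl}. For $d\ge3$ we apply Theorem \ref{t-order} together with $P(\lambda)\le P_\kappa(\lambda)+\kappa^{-1}|\Omega|\lambda^{d/2}$.
\end{proof}

\subsection{Step 3}
In this step and the next, $\Omega\subset\R^d$ is connected and $I_0\subset K^\circ$. Constants $C$ may depend on $\Omega$, $\sigma$, the tree and the exponents, but not on $K$ or $\lambda$. We begin by bounding $N_K$ in terms of channels.

\begin{lemma}\label{upper}
For $p\ge d/2$,
$$
\limsup_{\lambda\to\infty}\lambda^{-p}N_K(\lambda)\le C\,|\Omega\setminus K|+C\limsup_{\lambda\to\infty}\lambda^{-p}M(\lambda).
$$
\end{lemma}

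\begin{proof}
Consider the form $\E_K[v]=\int|\nabla v|^2d\mu$ in $L^2(\Omega,\mu)$, defined on all $v\in H^1_{\rm loc}(\Omega)\cap L^2(\mu)$ which vanish on $K$ and have finite energy. By Lemma \ref{l-w}(ii), the substitution $v=u/w$ gives $N_K(\lambda)\le N(\lambda;\E_K)$. Fix $q>p$ and put $\phi(t)=\min\{t^{1/2},t^q\}$. We shall prove that
\begin{equation}\label{packing}
\Pi(\lambda;\E_K)\le C\,|\Omega\setminus K|\,\lambda^{d/2}+C\sum_\gamma\phi(\lambda a_\gamma).
\end{equation}

This suffices. Indeed, we may assume $M(\lambda)=O(\lambda^p)$. Then the $a_\gamma$ are bounded, so $\lambda^{-p}M(\lambda)$ is bounded on $(0,\infty)$. Since
$$
\sum_\gamma\phi(\lambda a_\gamma)=\int_0^\infty M(\lambda/t)\,\phi'(t)\,dt,\qquad\int_0^\infty t^{-p}\phi'(t)\,dt<\infty,
$$
the lemma follows from \eqref{packing}, Fatou's lemma and Proposition \ref{key}.

\emph{Marked cubes.} Call a channel heavy if $\lambda a_\gamma>1$, and light otherwise. For a heavy channel let $n_\gamma=\lceil(\lambda a_\gamma)^{1/2}\rceil$. Walk down $\gamma$ and mark a cube as soon as the sum of the $r_I$ since the previous mark, or since the start, exceeds $R_\gamma/n_\gamma$. Mark the last cube too. At most $n_\gamma+1$ cubes of $\gamma$ are marked, and $\sum r_I\le R_\gamma/n_\gamma$ on every run of consecutive unmarked cubes of $\gamma$. Finally, mark $I_0$.

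Let $S_I'$ be the union of the cubes $J\subset S_I$ for which the path from $I$ to $J$, ends included, contains no marked cube. Within a run the sets $S_I'$ decrease, and for different runs of $\gamma$ they are disjoint subsets of $S_\gamma$. By \eqref{chan}, a heavy channel therefore satisfies
\begin{equation}\label{heavy}
\lambda\sum_{I\in\gamma}r_I\,\mu(S_I')\le\lambda\,\frac{R_\gamma m_\gamma}{n_\gamma}\le2(\lambda a_\gamma)^{1/2}.
\end{equation}

\emph{Discarding functions.} Take a family as in the definition of $\Pi(\lambda;\E_K)$. Lemma \ref{trunc} replaces it by disjointly supported functions $v_i$ which vanish on $K$, and sets $F_i$, such that
$$
\one_{F_i}\le v_i\le1,\qquad\E_K[v_i]<16\lambda\,\mu(F_i).
$$
Let $\kappa>0$ be a small constant, fixed below. Discard the functions with $|\{v_i\ne0\}|>\kappa\lambda^{-d/2}$. Discard also those whose mean value over some marked cube exceeds $\frac12$. Since $\sum_iv_i\le1$, each marked cube removes at most one function, and $I_0$ removes none. So the number of discarded functions is bounded by the right side of \eqref{packing}.

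\emph{The remaining functions.} Let $v,F$ be one of the remaining pairs, and let $v_I$ be the Lebesgue mean of $v$ over $I$. Suppose that $v_I\le\frac34$. Then $z=(v-\frac78)_+$ vanishes on at least $\frac17$ of $I$. The H\"older and Sobolev--Poincar\'e inequalities, applied to $z^2$, give
$$
\int_Iz^2dx\le C\,|\{v\ne0\}|^{1/d}\int_Iz\,|\nabla z|\,dx,
$$
and hence $\int_Iz^2\le C\kappa^{2/d}\lambda^{-1}\int_I|\nabla v|^2$. As $z=\frac18$ on $F$, the Harnack inequality \eqref{harnack} yields
$$
\mu(F\cap I)\le C\kappa^{2/d}\lambda^{-1}\int_I|\nabla v|^2d\mu .
$$
We fix $\kappa$ so small that the sum over all such cubes is at most $\mu(F)/2$.

Thus at least half of $\mu(F)$ lies in cubes $J$ with $v_J>\frac34$. Between such a cube and its nearest marked ancestor the mean of $v$ changes by more than $\frac14$. Multiplying by $\mu(F\cap J)$ and summing over $J$, we get
$$
\tfrac18\,\mu(F)\le\sum_{I\ne I_0}|v_I-v_{I^-}|\,\mu(F\cap S_I').
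$$
The Poincar\'e inequality on $I^*\cup(I^-)^*$, together with \eqref{harnack} and bounded overlap, gives $\sum_{I\neq I_0}r_I^{-1}|v_I-v_{I^-}|^2\le C\E_K[v]\le C\lambda\mu(F)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
1\le\frac{C\lambda}{\mu(F)}\sum_Ir_I\,\mu(F\cap S_I')^2 .
\end{equation}

Put $\alpha_\gamma=\mu(F\cap S_\gamma)/m_\gamma$ and $\beta_\gamma=\mu(F\cap S_\gamma)/\mu(F)$, and let
$$
X(F)=\lambda\sum_{\gamma\text{ heavy}}\ \sum_{I\in\gamma}r_I\,\mu(F\cap S_I'),\qquad
Y(F)=\sum_{\gamma\text{ light}}(\lambda a_\gamma)^q\alpha_\gamma .
$$
The heavy channels contribute at most $CX(F)$ to the right side of \eqref{energy}. With $q'=q/(q-1)$, the light ones contribute at most
$$
C\sum_{\gamma\text{ light}}\lambda a_\gamma\,\alpha_\gamma\beta_\gamma\le C\,Y(F)^{1/q}\Big(\sum_\gamma\alpha_\gamma\beta_\gamma^{q'}\Big)^{1/q'}.
$$
For the channels of level $j$, with $t=2^j\mu(F)$, we have $\sum\beta_\gamma\le1$, $\alpha_\gamma\le\min\{1,t\}$ and $\beta_\gamma\le\min\{1,1/t\}$. These channels add at most $\min\{t,t^{1-q'}\}$ to the last sum, which is therefore bounded in terms of $q$.

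It follows that $X(F)+Y(F)\ge1/C$ for every remaining pair. The sets $F_i$ are disjoint, so \eqref{heavy} and \eqref{chan} give
$$
\sum_i\big(X(F_i)+Y(F_i)\big)\le2\sum_\gamma\phi(\lambda a_\gamma).
$$
This proves \eqref{packing}.
\end{proof}

\subsection{Step 4}
For the converse we need cut-off functions for the shadows. By a \emph{multiplier} we mean a bounded function in $H^1(\Omega)$ which, if $\sigma\ne0$, is continuous on $\overline\Omega$.

\begin{assumption}\label{bumps}
For all but finitely many cubes $I$ there are multipliers $\theta_I\ge\one_{S_I}$ such that on each compact subset of $\Omega$ all but finitely many of them vanish, and for all finite sums
\begin{equation}\label{bessel}
\int_\Omega\Big|\nabla\sum_Ic_I\theta_I\Big|^2d\mu\le C_1\sum_I\frac{c_I^2}{r_I}.
\end{equation}
\end{assumption}

\begin{lemma}\label{lower}
Under Assumption \ref{bumps}, for $p\ge1$,
$$
\limsup_{\lambda\to\infty}\lambda^{-p}M(\lambda)\le C\limsup_{\lambda\to\infty}\lambda^{-p}N_K(\lambda).
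$$
\end{lemma}

\begin{proof}
Suppose that $N_K(\lambda)\le B\lambda^p$ for large $\lambda$. The operator generated by $Q_\sigma$ on $\D_K$ then has discrete spectrum. Zero is not an eigenvalue, because $\Omega$ is connected and the functions vanish on $I_0$. So $N_K(\lambda)=0$ for small $\lambda$.

Omit the finitely many channels that contain a cube $I$ for which $\theta_I$ is undefined or does not vanish on $K$. Take any $n_0$ of the other channels with $a_\gamma>1/\lambda$. Among them choose a family $\G$ with $\#\G\ge n_0/4$ whose levels are congruent modulo $4$. Any two of the sets $T_\gamma$ are nested or disjoint, and those of equal level are disjoint. Hence
$$
\sum_{\gamma\in\G}\ \sum_{\gamma'\in\G,\ T_{\gamma'}\subsetneq T_\gamma}\frac{\mu(T_{\gamma'})}{m_\gamma}\le\#\G\sum_{i\ge1}16^{-i}=\frac{\#\G}{15}.
$$
For $n\ge n_0/8$ of the channels the inner sum is at most $\frac14$, and we keep only these. Let $E_\gamma$ be $T_\gamma$ with all smaller sets $T_{\gamma'}$, $\gamma'\in\G$, removed. The sets $E_\gamma$ are disjoint and $\mu(E_\gamma)\ge m_\gamma/4$.

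Define a map $\Psi:\R^n\to L^2(\Omega)$ by
$$
\Psi c=w\sum_\gamma c_\gamma g_\gamma,\qquad g_\gamma=R_\gamma^{-1/2}\sum_{I\in\gamma}r_I\theta_I .
$$
By Lemma \ref{l-w}(iii) and \eqref{bessel}, $\Psi c$ lies in the closure of $\D_K$ and $Q_\sigma[\Psi c]\le C_1|c|^2$. So at most $N_K(C_1t^{-2})$ singular values of $\Psi$ exceed $t$.

On the other hand, $g_\gamma\ge R_\gamma^{1/2}$ on $T_\gamma$. The orthonormal functions $f_\gamma=\mu(E_\gamma)^{-1/2}w\one_{E_\gamma}$ therefore satisfy
$$
\langle wg_\gamma,f_\gamma\rangle\ge(R_\gamma\,\mu(E_\gamma))^{1/2}\ge\tfrac12a_\gamma^{1/2}\ge2t_0,\qquad t_0=\tfrac14\lambda^{-1/2}.
$$
Thus the trace norm of $\Psi$ is at least $2nt_0$. Consequently
$$
2nt_0\le nt_0+\int_{t_0}^\infty N_K(C_1t^{-2})\,dt\le nt_0+CB\,t_0^{1-2p}+B',
$$
where $B'$ does not depend on $\lambda$ or $n$. This gives $M(\lambda)\le CB\lambda^p+O(\lambda^{1/2})$.
\end{proof}

\begin{lemma}\label{conformal}
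Under the hypotheses of Theorem \ref{t-plane}, Assumption \ref{bumps} holds.
\end{lemma}

\begin{proof}
Let $\psi$ map the unit disc $\DD$ conformally onto $\Omega$, with $\psi(0)=x_{I_0}$. Put $z_I=\psi^{-1}(x_I)$, $\delta_I=1-|z_I|$ and $W=w\circ\psi$. By Koebe's theorem the hyperbolic metric of $\Omega$ is comparable to $k_\Omega$. So the Whitney squares have bounded hyperbolic diameter, each contains a hyperbolic disc of fixed radius about its centre, and $I\mapsto z_I$ is a quasi-isometry from the graph of neighbours to the hyperbolic disc. In particular, the discs $B(z_I,c\delta_I)$ are disjoint for some $c>0$.

The branches of the tree are geodesics of the graph, so their images are quasi-geodesics with uniform constants. Such a quasi-geodesic stays within bounded distance of the geodesic with the same end points \cite[Thm.~III.H.1.7]{bh}. Thus for $x\in S_I$ the point $z_I$ is within bounded hyperbolic distance of the segment $[0,\psi^{-1}(x)]$. It follows that $\psi^{-1}(S_I)\subset B(z_I,\Lambda\delta_I)$ with a constant $\Lambda$. We put
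$$
\theta_I(\psi(z))=\min\Big\{1,\Big(2-\frac{|z-z_I|}{\Lambda\delta_I}\Big)_+\Big\}.
$$
These are multipliers, by the conformal invariance of the Dirichlet integral and, for $\sigma\neq0$, by Carath\'eodory's theorem. Since $\delta_I\to0$, all but finitely many of them vanish on a given compact set.

If $z\in\DD\cap B(z_I,2\Lambda\delta_I)$, then the point $y\in[0,z]$ with $|y|=\min\{|z|,|z_I|\}$ is within bounded hyperbolic distance of $z_I$. By Lemma \ref{radial} and \eqref{harnack}, $W(z)\le2W(y)\le Cw(x_I)$. Using conformal invariance and \eqref{boj} we obtain
$$
\int_\Omega\Big|\nabla\sum_Ic_I\theta_I\Big|^2d\mu
\le C\,\Big\|\sum_I\frac{|c_I|\,w(x_I)}{\delta_I}\,\one_{B(z_I,2\Lambda\delta_I)}\Big\|^2_{L^2(\R^2)}
\le C\sum_Ic_I^2\,w(x_I)^2 .
$$
This is \eqref{bessel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-plane}]
If $M(\lambda)=o(\lambda)$, then Lemma \ref{upper} and \eqref{eK} give $e\le C|\Omega\setminus K|$ for all $K$, so $e=0$. If $M(\lambda)=O(\lambda^p)$, then Lemma \ref{upper} and \eqref{bracket} give $N(\lambda)=O(\lambda^p)$. So far we have used only that $\Omega$ is connected and has finite area.

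For the converse, Lemma \ref{conformal} allows us to apply Lemma \ref{lower}. If \eqref{weyl} holds, then $e_K\le L_2|\Omega\setminus K^\circ|$ by \eqref{eK}. Letting $K$ exhaust $\Omega$ we get $M(\lambda)=o(\lambda)$. The converse in (b) follows from $N_K\le N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-qh}]
The counting function of $A_\sigma$ lies between the Dirichlet and Neumann ones, so we may take $\sigma=0$. A square $J$ lies in at most $C(1+k_\Omega(x_0,x))$ shadows, for any $x\in J$. Hence $\sum_\gamma a_\gamma=\sum_I|S_I|<\infty$, which implies $M(\lambda)=o(\lambda)$.
\end{proof}

\section{Generalisations}\label{gen}

\subsection{Channels in higher dimensions}
Simple connectivity was used only to verify Assumption \ref{bumps}. For the Neumann Laplacian it can be replaced by a separation property of the kind introduced by Buckley and Koskela \cite{bk}.

\begin{proposition}
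Let $\Omega\subset\R^d$ be connected, $|\Omega|<\infty$ and $\sigma=0$. Suppose that there is $\Lambda\ge1$ such that, for every $I$, each path in $\Omega$ from $x_{I_0}$ to $S_I$ meets the closed ball $B_I=\overline B(x_I,\Lambda\ell(I))$. Then \eqref{weyl} holds if and only if $M(\lambda)=o(\lambda^{d/2})$. This condition is sufficient without the separation hypothesis.
\end{proposition}

\begin{proof}
In view of \eqref{eK} and Lemmas \ref{upper} and \ref{lower}, it is enough to check Assumption \ref{bumps}. A compact connected set $K\subset\Omega$ containing $x_{I_0}$ meets only finitely many balls $2B_I$, because the corresponding sides $\ell(I)$ are bounded below. If $x_{I_0}\notin2B_I$, let $O_I$ be the component of $\Omega\setminus B_I$ containing $x_{I_0}$. Put $\theta_I=(2-|x-x_I|/(\Lambda\ell(I)))_+$ on $O_I$ and $\theta_I=1$ elsewhere in $\Omega$. Then $\theta_I$ is locally Lipschitz, equals $1$ on $S_I$, and vanishes on $K$ if $K\cap2B_I=\emptyset$. Moreover $|\nabla\theta_I|\le\ell(I)^{-1}\one_{2B_I}$, so \eqref{bessel} follows from \eqref{boj}.
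\end{proof}

\subsection{Graphs and non-local forms}
Assumption \ref{markov} also holds for forms $\iint(u(x)-u(y))^2\,dJ(x,y)$ with $J\ge0$, to which a non-negative potential may be added. Let $\lambda_k$ be the min-max values of such a form. Let $\Lambda_k$ be the infimum, over $k$ disjointly supported functions, of their largest Rayleigh quotient. Proposition \ref{key} with $p=1/\alpha$ shows that for all $\alpha,b>0$
$$
\Lambda_k\ge b\,k^\alpha\quad\forall\,k\qquad\Longrightarrow\qquad\lambda_k\ge c_\alpha\,b\,k^\alpha\quad\forall\,k,
$$
where $c_\alpha>0$ depends only on $\alpha$. The logarithm in the higher order Cheeger inequality is thus absent from bounds of power type.

\appendix

\section{}

\begin{lemma}\label{l-w}
Let $\Omega$ be connected, $|\Omega|<\infty$, and let $K\subset\Omega$ be compact with $I_0\subset K^\circ$.
\begin{enumerate}
\item[(i)] The minimiser $w$ exists and is unique. It is continuous and superharmonic in $\Omega$ and harmonic outside $I_0$. Moreover, $0<w\le1$ and
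\begin{equation}\label{harnack}
\sup_{I^*}w\le C\inf_{I^*}w\qquad\forall\,I.
\end{equation}
\item[(ii)] If $u\in\D_K$, then $\int|\nabla(u/w)|^2d\mu\le Q_\sigma[u]$.
\item[(iii)] If $\varphi$ is a multiplier vanishing on $K$, then $w\varphi$ lies in the closure of $\D_K$ in $\V$, and $Q_\sigma[w\varphi]=\int|\nabla\varphi|^2d\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Truncation to $[0,1]$ maps $\D$ and $\V$ into themselves and does not increase $Q_\sigma$. Since $|\Omega|<\infty$, a truncated minimising sequence is bounded in $\V$. This gives a minimiser with $0\le w\le1$, which is a limit in $\V$ of functions $w_n\in\D$ with $0\le w_n\le1$. Two minimisers have the same gradient and boundary component, so they coincide. The Euler equation reads
\begin{equation}\label{euler}
Q_\sigma(w,v)=0\qquad\text{for all }v\in\V\text{ vanishing on }I_0 .
\end{equation}
Hence $w$ is harmonic outside $I_0$. It is continuous because the points of $\pd I_0$ are regular. As it takes its maximum on $I_0$, it is superharmonic, and thus positive. Harnack's inequality gives \eqref{harnack} with a uniform constant when $\frac54I$ does not meet $I_0$, and there are only finitely many other cubes.

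(ii) Let $u$ be bounded and $\eps>0$. Approximating $w$ by $w_n$ shows that $v=u^2/(w+\eps)$ belongs to $\V$. By \eqref{euler},
$$
Q_\sigma[u]=Q_\sigma[u]-Q_\sigma(w,v)
=\int_\Omega(w+\eps)^2\Big|\nabla\frac u{w+\eps}\Big|^2dx+\int_{\pd\Omega}\frac{\eps u^2}{w+\eps}\,d\sigma .
$$
Let $\eps\to0$ and use Fatou's lemma. For unbounded $u$, truncate and use Fatou's lemma again.

(iii) The functions $w_n\varphi$ and $w_n\varphi^2$ lie in $\D_K$ and converge in $\V$ to $w\varphi$ and $w\varphi^2$. Now apply \eqref{euler} in the identity $Q_\sigma[w\varphi]=\int|\nabla\varphi|^2d\mu+Q_\sigma(w,w\varphi^2)$.
\end{proof}

\begin{lemma}\label{radial}
Under the hypotheses of Theorem \ref{t-plane}, let $\psi:\DD\to\Omega$ be conformal with $\psi(0)=x_{I_0}$, and let $W=w\circ\psi$. Then $W(z)\le2W(y)$ for all $z\in\DD$ and $y\in[0,z]$.
\end{lemma}

\begin{proof}
For $\sigma=0$ there is nothing to prove. Let $\sigma\ne0$ and $0<t<W(z)$, and let $O$ be the component of $\{x\in\Omega:w(x)>t\}$ containing $\psi(z)$. We claim that $I_0\subset O$.

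Otherwise $O\cap I_0=\emptyset$. Let $\tilde w=t$ on $O$ and $\tilde w=w$ elsewhere, so that $\tilde w\in H^1(\Omega)$ and $0\le\tilde w\le w$. By smoothing $\tilde w\circ\psi$ on the closed disc we find multipliers $0\le f_n\le1$ which converge to $\tilde w$ in $H^1(\Omega)$. The functions $\min\{f_n,w_n\}\in\D$ also converge to $\tilde w$ in $H^1(\Omega)$, and their norms in $L^2(\sigma)$ do not exceed those of $w_n$. A weak limit of them is an element of $\V$ which equals $1$ on $I_0$ and has energy at most $Q_\sigma[w]-\int_O|\nabla w|^2$. By minimality $w$ is constant on $O$. Then $O$ is both open and closed in $\Omega$, a contradiction.

So there is a path in $\DD$ from $0$ to $z$ on which $W>t$. After a rotation, $0\le y\le z$ are real. The path and its complex conjugate form a closed curve. Either $y$ lies on this curve, or the curve has odd winding number about $y$. The superharmonic function $W(\zeta)+W(\bar\zeta)$ exceeds $t$ on the curve, so the minimum principle gives $2W(y)\ge t$. Now let $t\to W(z)$.
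\end{proof}

\end{document}
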